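# Finite generation of cohomology for connected graded Hopf algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Etingof–Ostrik finite generation conjecture for all finite-dimensional connected graded Hopf algebras in characteristic $p>0$. This removes the cocommutativity hypothesis from Wilkerson's theorem of 1981. The result extends to finitely generated connected graded Hopf algebras of finite Gelfand–Kirillov dimension, to finite-dimensional Hopf algebras that are connected and local, and to smash products of these with arbitrary finite group schemes. We also prove that finite generation is preserved by central extensions.

## 1. Introduction

Throughout, $k$ is a field of characteristic $p>0$. For an augmented algebra $A$, write
$$E(A,M)=\operatorname{Ext}^*_A(k,M),\qquad E(A)=E(A,k).$$
We say that $A$ has *finitely generated cohomology* (fgc) if $E(A,M)$ is a noetherian graded right $E(A)$-module for every finite-dimensional $A$-module $M$. Taking $M=k$ shows that $E(A)$ is then a finitely generated algebra.

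Li and Zhou [LZ] study how much of the classical theory of connected graded Hopf algebras survives without commutativity or cocommutativity. They use PBW bases to triangularize the Adams operators. These bases also bound the growth of cohomology (see Corollary 8), but they do not give the main classical theorem about it, which is finite generation. Whether every finite-dimensional Hopf algebra has fgc was asked by Friedlander and Suslin [FS] and conjectured by Etingof and Ostrik [EO, Conjecture 2.18].

### Previous results

Golod, Venkov and Evens proved fgc for finite groups. Wilkerson [Wi] proved finite generation for finite-dimensional connected graded **cocommutative** Hopf algebras. Friedlander and Suslin [FS] proved fgc for all finite group schemes, and Drupieski [Dr] for finite supergroup schemes.

The known noncocommutative cases include:

- commutative Hopf algebras and small quantum groups;
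- Drinfeld doubles of finite group schemes [Ne] and quasi-split abelian extensions [AN];
- complex pointed Hopf algebras over abelian groups [AAPW];
- families of dimension $p^3$ [ESW, NWW1].

Nguyen, Wang and Witherspoon [NWW2] obtained general criteria in characteristic $p$, under the assumption that the relevant spectral sequence collapses. Andruskiewitsch and Natale [AN, Question 1.1] ask whether fgc is preserved by extensions. This is known when the kernel is semisimple [AAPW].

### New results

A Hopf algebra is *connected* if its coradical is $k$. A finite-dimensional Hopf algebra is *local* if its augmentation ideal is nilpotent. Graded Hopf algebras may be taken with or without the Koszul sign rule. For a finite group scheme $G$ we put $kG=\mathcal O(G)^*$.

**Theorem A.** *Let $H$ be either*

*(a) a connected graded Hopf algebra that is finitely generated and has finite Gelfand–Kirillov dimension, or*

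*(b) a finite-dimensional Hopf algebra that is connected and local.*

*Then $H$ has fgc. More generally, the smash product $H\rtimes kG$ has fgc for every finite group scheme $G$ acting on $H$ by Hopf automorphisms, assumed graded in case (a).*

In particular, every finite-dimensional connected graded Hopf algebra satisfies the Etingof–Ostrik conjecture. The Friedlander–Suslin theorem enters the proof only when $G\neq1$.

**Theorem B.** *Let $K$ be a central Hopf subalgebra of a finite-dimensional Hopf algebra $H$. If $H/K^+H$ has fgc, then so does $H$.*

This answers the question of Andruskiewitsch and Natale for all central extensions, with no splitting hypothesis and no further condition on the quotient. We do not settle their question for arbitrary extensions, nor the full Etingof–Ostrik conjecture.

### Method

We follow Wilkerson's strategy of inducting along central extensions and using an ascending chain condition to kill a transgression. He controls the transgression with Steenrod operations, which require cocommutativity. We replace them by an elementary property of the divided power variables in Tate's resolutions [Ta]. The result, Theorem 2, is a Hilbert basis theorem for Ext algebras that needs no Hopf structure on the algebras involved. Its last step is modelled on an argument of Evens [Ev].

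## 2. Conventions

The property fgc descends from $\bar k$ to $k$ by faithful flatness. For finite-dimensional Hopf algebras it also ascends [NWW2, Lemma 3.1]. We therefore assume that $k$ is algebraically closed.

Differential graded (dg) objects have a homological degree in $\mathbb Z$ and an independent parity in $\mathbb Z/2$. **All signs are governed by parity**, including those implicit in the words "central" and "commutator". Differentials are odd and have degree $-1$. An ordinary algebra is even and lies in homological degree $0$. A graded Hopf algebra with the Koszul sign rule ($p$ odd) also lies in homological degree $0$, with parity given by its internal degree.

All dg algebras are augmented and concentrated in degrees $\ge0$. For a left dg $A$-module $M$, put $E(A,M)=H^*\operatorname{RHom}_A(k,M)$. We view Ext classes as morphisms of arbitrary degree and parity in the derived category, so $E(A)$ acts on the right by composition.

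A dg algebra has fgc if $E(A,M)$ is graded noetherian whenever $M$ has finite-dimensional total homology. By truncation and long exact sequences, it suffices to test finite-dimensional $H_0(A)$-modules. So this agrees with the earlier definition. The property is invariant under quasi-isomorphisms.

**Lemma 1.** *Let $A\to\Gamma$ be a map of dg algebras such that $\Gamma$ is a perfect left dg $A$-module. If $\Gamma$ has fgc, then so does $A$.*

*Proof.* If $M$ has finite-dimensional homology, so does $M'=\operatorname{RHom}_A(\Gamma,M)$. By adjunction, $E(A,M)\cong E(\Gamma,M')$. This is noetherian over $E(\Gamma)$, which acts through $E(A)$. ∎

## 3. A Hilbert basis theorem for Ext algebras

Let $D=k\langle T\rangle$ be the divided power Hopf algebra on an even variable of degree $d\ge2$, with zero differential. It has basis $T^{(j)}$, $j\ge0$, and
$$T^{(i)}T^{(j)}=\binom{i+j}{i}T^{(i+j)},\qquad \Delta T^{(j)}=\sum_{i=0}^jT^{(i)}\otimes T^{(j-i)}.$$

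Call an inclusion of dg algebras $A\subset\Gamma$ a *divided power extension* if the following two conditions hold.

1. As a right $A$-module, $\Gamma$ has a basis of even elements $t_0=1,t_1,t_2,\dots$ with $\deg t_j=jd$.
2. There is a dg algebra map $\rho:\Gamma\to D\otimes\Gamma$ with
$$\rho(a)=1\otimes a\quad(a\in A),\qquad \rho(t_j)=\sum_{i=0}^jT^{(i)}\otimes t_{j-i}.$$

These formulas make $\Gamma$ a $D$-comodule.

**Theorem 2.** *Let $A\subset\Gamma$ be a divided power extension. If $\Gamma$ has fgc, then so does $A$.*

*Proof.* **Step 0: a natural filtration.** For degree reasons, the differential of $t_j$ lies in $\bigoplus_{i<j}t_iA$. So $\Gamma$ is semifree as a right $A$-module, and $\Gamma\otimes_A-$ preserves quasi-isomorphisms.

For a dg $\Gamma$-module $L$, let $\Gamma$ act on $D\otimes L$ through $\rho$. The natural map of dg $\Gamma$-modules
$$\Gamma\otimes_AL\longrightarrow D\otimes L,\qquad \gamma\otimes l\longmapsto\rho(\gamma)(1\otimes l)$$
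is unitriangular, hence an isomorphism. Let $D_{>j}$ be the ideal spanned by the $T^{(i)}$ with $i>j$, and put $F_jL=(D/D_{>j})\otimes L$. There are natural exact sequences
$$0\to T^{(j)}\otimes L\to F_jL\to F_{j-1}L\to0,\tag{1}$$
in which the first term is a shift of $L$. All these functors preserve quasi-isomorphisms.

Put $N=\Gamma\otimes_Ak=D$ and $N_j=F_jk$. Let $\pi:N\to k$ and $\pi_j:N_j\to k$ be the projections onto $N_0=k$. We record three facts.

- The algebra $\Gamma$ acts on $N$ through a dg algebra map $\Gamma\to D$. So homogeneous ideals of $D$ are dg submodules of $N$.
- For a dg $\Gamma$-module $M$, adjunction gives $E(A,M)=\operatorname{Ext}_\Gamma(N,M)$. A class $\eta\in E(A)$ acts by precomposition with $\tilde\eta=\Gamma\otimes_A\eta$. For $M=k$, the class $\eta$ itself corresponds to $\pi\tilde\eta$.
- For $b\in E(\Gamma)$, the endomorphism of $N$ induced by the restriction of $b$ to $A$ is compatible with the endomorphisms $F_j(b)$ of the $N_j$. By (1), these induce $b$ on each $kT^{(j)}$.

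**Step 1: there are a power $q$ of $p$ and a class $\eta\in E^{qd}(A)$ such that $\pi\tilde\eta$ sends $T^{(q)}$ to $1$ on homology.** Put
$$I_j=\{b\in E(\Gamma): b\pi_j=0\text{ in }\operatorname{Ext}_\Gamma(N_j,k)\}.$$
This is a graded right ideal, because $bc\,\pi_j=b\pi_jF_j(c)$. Also $I_j\subset I_{j+1}$, because $\pi_{j+1}$ factors through $\pi_j$. As $E(\Gamma)$ is right noetherian, we can choose a power $q>1$ of $p$ with $I_{q-1}=I_q$.

Since $\binom qi=0$ in $k$ for $0<i<q$, the subspace
$$J=\operatorname{span}\{T^{(j)}:j\ne0,q\}$$
is an ideal of $D$. This is the only use of the characteristic in the proof. We obtain a commutative diagram of dg $\Gamma$-modules with exact rows:
$$\begin{array}{ccccccccc}
0&\to&kT^{(q)}&\to&N_q&\to&N_{q-1}&\to&0\\
&&\|&&\downarrow&&\downarrow{\scriptstyle\pi_{q-1}}\\
0&\to&kT^{(q)}&\to&D/J&\to&k&\to&0.
\end{array}$$

Let $u:kT^{(q)}\to k$ send $T^{(q)}$ to $1$. Let $a\in E^{qd+1}(\Gamma)$ be the image of $u$ under the connecting map of the bottom row. By exactness, $a$ pulls back to zero on $D/J$, and hence on $N_q$. Thus $a\in I_q=I_{q-1}$.

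The connecting map of the top row therefore sends $u$ to $a\pi_{q-1}=0$. So $u$ extends to a class in $\operatorname{Ext}^{qd}_\Gamma(N_q,k)$. Its pullback to $N$ is the required class $\eta$.

**Step 2: on homology, $\tilde\eta$ sends $T^{(j+q)}$ to $T^{(j)}$ for all $j\geq 0$.** The coaction $\rho$ is right $A$-linear, and $D$ has zero differential. So the functor $P\mapsto H_*(\Gamma\otimes_AP)$ on the derived category of $A$ takes values in $D$-comodules. Its value at $k$ is the regular comodule $D$.

Hence $\varphi=H_*(\tilde\eta)$ is a comodule endomorphism of $D$, and so $\varphi=(1\otimes\pi\varphi)\Delta$. By Step 1, $\pi\varphi$ is the functional dual to $T^{(q)}$. The claim follows.

**Step 3: noetherianity.** Let $M$ be a finite-dimensional $H_0(A)$-module. Since $d\ge2$, we have $H_0(A)=H_0(\Gamma)$, so $M$ is a dg $\Gamma$-module.

Put $X=E(A,M)=\operatorname{Ext}_\Gamma(N,M)$. Let $X_j\subset X$ be the image of $\operatorname{Ext}_\Gamma(N_j,M)$, with $X_{-1}=0$. This increasing filtration is exhaustive, because $\operatorname{Ext}^n_\Gamma(D_{>j},M)=0$ for $n<(j+1)d$.

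Put $Y_j=\operatorname{Ext}_\Gamma(kT^{(j)},M)$, a shifted copy of $E(\Gamma,M)$. Let $Z_j\subset Y_j$ be the image of $\operatorname{Ext}_\Gamma(N_j,M)$. The long exact sequence of (1) identifies $Z_j$ with the cokernel of $\operatorname{Ext}_\Gamma(N_{j-1},M)\to\operatorname{Ext}_\Gamma(N_j,M)$. This gives maps
$$\bigoplus_jY_j\ \supset\ \bigoplus_jZ_j\ \twoheadrightarrow\ \bigoplus_jX_j/X_{j-1}=\operatorname{gr}X.\tag{2}$$
By Step 0 they are $E(\Gamma)$-linear.

Now $N_j$ is the homological truncation $\tau_{\le jd}N$. So $\tilde\eta$ induces compatible morphisms $N_{j+q}\to N_j$. By Step 2, the induced morphisms $kT^{(j+q)}\to kT^{(j)}$ are the evident identifications. Thus $\eta$ acts compatibly on the three terms of (2), and its action $Y_j\to Y_{j+q}$ is the identity of $E(\Gamma,M)$.

Let a central indeterminate $\xi$ act as $\eta$. Then
$$\bigoplus_jY_j\cong E(\Gamma,M)^{\oplus q}\otimes k[\xi].$$
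This is a noetherian graded $E(\Gamma)[\xi]$-module by Hilbert's basis theorem. By (2), so is $\operatorname{gr}X$.

Every graded $E(A)$-submodule of $X$ has an associated graded $E(\Gamma)[\xi]$-submodule in $\operatorname{gr}X$. Two nested submodules with the same associated graded are equal, because the filtration is exhaustive and bounded below. Hence $X$ is noetherian over $E(A)$. ∎

## 4. Central extensions

**Proposition 3.** *Let $A$ be an ordinary augmented algebra. Let $x\in A$ be central with $x^m=0$, where $m\ge2$, and suppose that $A$ is free over $k[x]/(x^m)$. If $A/xA$ has fgc, then so does $A$.*

*Proof.* Adjoin an odd exterior variable $e$ of degree $1$ and an even divided power variable $t$ of degree $2$:
$$C=A\otimes\Lambda(e),\qquad \Gamma=C\otimes k\langle t\rangle,$$
$$\partial e=x,\qquad \partial t^{(j)}=x^{m-1}e\,t^{(j-1)}.$$
As a complex, $\Gamma$ is
$$\cdots\xrightarrow{x}A\xrightarrow{x^{m-1}}A\xrightarrow{x}A.$$
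By freeness, $\Gamma\to A/xA$ is a quasi-isomorphism, so $\Gamma$ has fgc. The coproduct of $k\langle t\rangle$ makes $C\subset\Gamma$ a divided power extension with $t_j=t^{(j)}$. By Theorem 2, $C$ has fgc. Since $C$ is perfect over $A$, Lemma 1 finishes the proof. ∎

**Proof of Theorem B.** By the Nichols–Zoeller theorem [Mo, 3.1.5], $H$ is free over $K$. Let $f$ be the primitive idempotent of $K$ with $\varepsilon(f)=1$. Then $fK$ is the coordinate ring of a connected finite group scheme. By [Wa, 14.4],
$$fK\cong k[x_1,\dots,x_r]/(x_1^{m_1},\dots,x_r^{m_r}).$$

The algebra $fH$ is a direct factor of $H$, and $E(H,M)=E(fH,fM)$. So it suffices to treat $fH$. Put $A_i=fH/(x_1,\dots,x_i)$. Then $A_r=H/K^+H$ has fgc, and $A_{i-1}$ is free over the central subalgebra $k[x_i]/(x_i^{m_i})$. Applying Proposition 3 for $i=r,\dots,1$ shows that $A_0=fH$ has fgc. ∎

## 5. Central primitive elements

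**Lemma 4.** *Let $H\ne k$ be as in Theorem A(a). Then $H$ contains a nonzero homogeneous central primitive element, and it satisfies the ascending chain condition on homogeneous ideals.*

*Proof.* In this proof "degree" means internal degree. Let $x_1,\dots,x_r$ be linearly independent homogeneous primitives. Then the $2^r$ products $x_{i_1}\cdots x_{i_l}$ with $i_1<\dots<i_l$ are linearly independent. Indeed, the iterated reduced coproduct into $(H^+)^{\otimes l}$ kills the shorter products and sends those of length $l$ to linearly independent signed symmetrizations.

By hypothesis, $\dim H_{\le n}$ grows at most polynomially. We deduce:

$(*)$ There is no infinite sequence of nonzero homogeneous primitives $x_i$ with $0<\deg x_{i+1}-\deg x_i\le c$ for a constant $c$.

Such a sequence would give $2^r$ independent elements in degrees $O(r^2)$.

Let $H$ be generated in degrees $\le c$. Suppose that a homogeneous primitive $x$ is not central, and choose a homogeneous $h$ of least degree with $[x,h]\ne0$. Then $0<\deg h\le c$. The tensor factors of $\Delta h-h\otimes1-1\otimes h$ have smaller degree, so they commute with $x$. Therefore $[x,h]$ is primitive.

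Start with a nonzero element of least positive degree, which is primitive, and repeat this construction. By $(*)$, we reach a nonzero central primitive.

For the chain condition, let $H'=\bigoplus_n(H^+)^n/(H^+)^{n+1}$, graded by $n$ and with the parity inherited from $H$. This Hopf algebra has polynomial growth, so $(*)$ holds for it. It is generated by the finite-dimensional space $L_1=H'_1$, which consists of primitives. The spaces $L_{i+1}=[L_1,L_i]$ consist of primitives of degree $i+1$, so they eventually vanish.

Thus $H'$ is generated by a finite-dimensional space $L=\bigoplus L_i$ that is closed under commutators. Filtering by word length in $L$ gives a finitely generated algebra that is commutative up to signs. So $H'$ is noetherian. The $H^+$-adic filtration of $H$ is finite in each internal degree, so the chain condition passes to homogeneous ideals of $H$. ∎

**Lemma 5.** *Let $H\ne k$ be as in Theorem A(b). Then its Drinfeld double $\mathcal D$ is connected and local, and $H$ contains a nonzero central primitive element.*

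*Proof.* Both $H$ and $H^*$ are connected and local. As a coalgebra, $\mathcal D=H^{*\mathrm{cop}}\otimes H$, which is connected.

Every simple $\mathcal D$-module has a nonzero $H$-invariant vector, so it is a quotient of $P=\mathcal D\otimes_Hk$. The module $P$ is free of rank one over the local algebra $H^*$. Its unique maximal $H^*$-submodule must be the kernel of the augmentation $P\to k$. Hence $k$ is the only simple $\mathcal D$-module, and $\mathcal D$ is local.

The adjoint action and the coproduct make $H$ a Yetter–Drinfeld module, that is, a $\mathcal D$-module. It has the submodule $k1$, and $H/k1$ contains a trivial submodule. Let $0\ne x\in H^+$ represent a generator of the latter.

Since $H^+$ is stable under the adjoint action, $h_{(1)}xS(h_{(2)})=\varepsilon(h)x$ for all $h$. So $x$ is central. Triviality of the coaction gives $\Delta x-1\otimes x\in H\otimes1$. Applying $1\otimes\varepsilon$ shows that $x$ is primitive. ∎

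## 6. Proof of Theorem A

With a group scheme acting, we cannot remove central variables one at a time, because there may be no invariant line. We adjoin all the divided power variables together and separate them after a Frobenius twist.

**Proposition 6.** *Let $G$ be a finite group scheme whose component group is a $p$-group. Let $G$ act on an augmented algebra $H$ in homological degree $0$, preserving parity. Let $V\subset H^+$ be a finite-dimensional, central, $G$-stable subspace. Suppose that $H$ is free over the subalgebra $R$ generated by $V$, and that one of the following holds:*

*(i) $V$ is even and $R=S(V)$;*

*(ii) $V$ is even and $R=S(V)/(v^p:v\in V)$;*

*(iii) $V$ is odd and $R=\Lambda(V)$.*

*Put $B=H/VH$. If $B\rtimes kG$ has fgc, then so does $H\rtimes kG$.*

*Proof.* **Step 1: an equivariant resolution.** We construct the following $G$-equivariant data:

- a dg algebra map $H\to C$, with $C$ perfect over $H$;
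- a finite-dimensional even $G$-module $W$, concentrated in a single degree, either $1$ or $2$;
- a linear map $w\mapsto z_w$ of degree $-1$ from $W$ to the odd central cycles of $C$, with $z_w^2=0$.

Let $k\langle W\rangle$ be the divided power algebra on $W$. The data will have the property that
$$C\otimes k\langle W\rangle,\qquad \partial w^{(j)}=z_w\,w^{(j-1)},\tag{3}$$
maps quasi-isomorphically onto $B$. The differential in (3) is equivariant, because it is obtained from $z$ and the component $k\langle W\rangle\to W\otimes k\langle W\rangle$ of the coproduct.

In case (iii), take $C=H$. Let $W$ be an even copy of $V$ in degree $1$, and let $z$ identify it with $V$. Then $R\otimes k\langle W\rangle$ is the standard resolution of $k$ over an exterior algebra. Freeness of $H$ over $R$ gives the claim.

In cases (i) and (ii), put $S=S(V)$ and let $\mathcal B=\bigoplus_iS\otimes(S^+)^{\otimes i}$ be the normalized bar resolution of $k$ over $S$. With the shuffle product, it is a $G$-equivariant commutative dg $S$-algebra whose odd elements square to zero. Put $C=H\otimes_S\mathcal B$. It is perfect over $H$, since $\mathcal B$ is homotopy equivalent over $S$ to the finite Koszul resolution.

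In case (i), take $W=0$. Then $C\simeq B$ by freeness.

In case (ii), let $W$ be a copy of $\{v^p:v\in V\}\subset S$, placed in degree $2$. Let $z_w$ be the bar element $[w]$. It is a cycle in $C$, since $w$ maps to zero in $H$.

To check the quasi-isomorphism in this case, we may assume $H=R$, by freeness. The $p$-th powers of a basis of $V$ form a regular sequence in $S$. So $H_*(C)=\operatorname{Tor}^S_*(R,k)$ is the exterior algebra on the space of classes $z_w$, and $\Lambda(z_W)\to C$ is a quasi-isomorphism. Filtering by divided power degree shows that it remains one after adjoining $k\langle W\rangle$. Finally, $\Lambda(z_W)\otimes k\langle W\rangle\simeq k$, as required.

**Step 2: a tower of divided power extensions.** The Hopf algebra $k\langle W\rangle$ is the graded dual of $S(W^*)$. Choose a power $q>1$ of $p$ so large that the corresponding iterated Frobenius kills the identity component $G^0$. Then $G^0$ acts trivially on $\{y^q:y\in W^*\}$, so $G$ acts on this space through a $p$-group.

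We can therefore choose a basis $y_1,\dots,y_r$ of $W^*$ such that each $y_i^q$ is invariant modulo the span of $y_{i+1}^q,\dots,y_r^q$. Let $w_1,\dots,w_r$ be the dual basis. For $0\le i\le r$, put
$$D_i=\operatorname{span}\{w_1^{(\alpha_1)}\cdots w_r^{(\alpha_r)}:\alpha_j<q\text{ for }j>i\}.$$
This is the graded dual of $S(W^*)/(y_{i+1}^q,\dots,y_r^q)$, so it is a $G$-stable Hopf subalgebra of $k\langle W\rangle$. We obtain dg algebras
$$\Gamma_0\subset\Gamma_1\subset\dots\subset\Gamma_r,\qquad \Gamma_i=(C\otimes D_i)\rtimes kG.$$

For $i\ge1$, the element $y_i^q$ is primitive and invariant in the graded dual of $D_i$. Dualizing the inclusion of $k[y_i^q]$ gives a $G$-invariant Hopf map $f_i:D_i\to k\langle T\rangle$, where $\deg T=q\deg w_i\ge2$. It sends $w_i^{(jq)}$ to $T^{(j)}$ and kills the other basis monomials. Define
$$\rho(c\otimes\delta\otimes g)=\sum f_i(\delta_{(1)})\otimes(c\otimes\delta_{(2)}\otimes g).$$

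This is an algebra map $\Gamma_i\to k\langle T\rangle\otimes\Gamma_i$, since $f_i$ is an invariant Hopf map. It commutes with $\partial$, by coassociativity and cocommutativity of $D_i$. It sends $a\in\Gamma_{i-1}$ to $1\otimes a$.

The elements $t_j=w_i^{(jq)}$ satisfy $\rho(t_j)=\sum_lT^{(l)}\otimes t_{j-l}$. They form a right $\Gamma_{i-1}$-basis of $\Gamma_i$, because Lucas' theorem gives
$$w_i^{(jq)}w_i^{(l)}=w_i^{(jq+l)}\qquad(0\le l<q).$$
Thus $\Gamma_{i-1}\subset\Gamma_i$ is a divided power extension.

**Step 3: descent.** By Step 1, $\Gamma_r\simeq B\rtimes kG$, which has fgc. By Theorem 2, so does $\Gamma_0$.

Since $D_0$ is finite-dimensional, $C\otimes D_0$ has a finite filtration by shifts of $C$. So it is perfect over $H$. As a left $H\rtimes kG$-module,
$$\Gamma_0\cong(H\rtimes kG)\otimes_H(C\otimes D_0),$$
which is therefore perfect. Now apply Lemma 1. ∎

**Proof of Theorem A.** *Reduction to a $p$-group of components.* Write $G=G^0\rtimes\Pi$ with $\Pi$ a finite group, and let $P\subset\Pi$ be a Sylow $p$-subgroup. Put
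$$A=H\rtimes kG,\qquad A'=H\rtimes k(G^0\rtimes P).$$
Summation over $\Pi/P$ defines the usual transfer $\operatorname{tr}:E(A',M)\to E(A,M)$. It satisfies
$$\operatorname{tr}(\operatorname{res}(m)\,b)=m\operatorname{tr}(b),\qquad \operatorname{tr}(1)=[\Pi:P]\ne0.$$
Hence every $E(A)$-submodule $U\subset E(A,M)$ satisfies $\operatorname{tr}(\operatorname{res}(U)E(A'))=U$. So fgc for $A'$ implies fgc for $A$, and we may assume $\Pi=P$.

*Choice of $V$.* Suppose $H\ne k$. Let $V_0$ be the space of all central primitives, taken in one fixed internal degree in case (a). By Lemmas 4 and 5 we can arrange that $V_0\neq0$. It is finite-dimensional. It is also $G$-stable, because its defining conditions are linear and commute with base change.

If $V_0$ is odd, take $V=V_0$. Its elements square to zero by centrality, so there is a Hopf map $\Lambda(V)\to H$.

If $V_0$ is even, put $V_{i+1}=\{v^p:v\in V_i\}$. These are $G$-stable spaces of central primitives, of nonincreasing dimension. There are two possibilities.

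- The $V_i$ eventually vanish, as always happens in case (b). Let $V$ be the last nonzero one. There is a Hopf map $S(V)/(v^p)\to H$.
- Their dimensions stabilize at a positive value. Let $V=V_i$ for some $i$ in the stable range. There is a Hopf map $S(V)\to H$.

Each of the three Hopf maps is injective on primitives. For the first two, the primitive space of the source is $V$. For the third, it is $\bigoplus_j\{v^{p^j}:v\in V\}$, whose summands embed in distinct internal degrees of $H$.

A coalgebra map from a connected coalgebra that is injective on primitives is injective ([Mo, 5.3.1], [MM, 3.9]). So $V$ generates a Hopf subalgebra $R$ of one of the three types in Proposition 6. Moreover, $H$ is free over $R$, by Milnor–Moore [MM, 4.4] in case (a) and by Nichols–Zoeller in case (b).

*Induction.* The quotient $H/VH$ again satisfies the hypotheses of Theorem A and carries an action of $G$. Repeating the construction, we reach $k$ after finitely many steps. This follows from the chain condition of Lemma 4 in case (a), and from finite dimensionality in case (b).

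The algebra $k\rtimes kG=kG$ has fgc by [FS, Theorem 1.1]. Applying Proposition 6 along the chain of quotients proves that $H\rtimes kG$ has fgc. ∎

## 7. Consequences and sharpness

In the two corollaries, Hopf algebras are taken without the sign rule.

**Corollary 7.** *Let $H$ be finite-dimensional, connected and local; for example, let $H$ be finite-dimensional and connected graded. Then its Drinfeld double has fgc. Every finite tensor category Morita equivalent to $\operatorname{Rep}H$ satisfies the Etingof–Ostrik conjecture.*

*Proof.* The first assertion follows from Lemma 5 and Theorem A(b). Morita equivalent finite tensor categories have equivalent Drinfeld centers. A finite tensor category has fgc whenever its center does [NP, §3]. ∎

By [LZ, Theorem 2.4], a finite-dimensional connected graded Hopf algebra has PBW generators $z_1,\dots,z_r$ with heights $h_i\ge2$. The monomials $z_1^{n_1}\cdots z_r^{n_r}$ with $n_i<h_i$ form a basis. Both $z_i^{h_i}$ and $[z_i,z_j]$, for $j<i$, are polynomials in $z_1,\dots,z_{i-1}$.

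**Corollary 8.** *For such an $H$, the ring $E(H)$ is a finitely generated graded-commutative algebra of Krull dimension at most $r$. The Poincaré series of $\operatorname{Ext}^*_H(M,M')$ is rational for all finite-dimensional modules $M,M'$.*

*Proof.* The cohomology ring of a Hopf algebra is graded-commutative, and $\operatorname{Ext}^*_H(M,M')\cong E(H,M'\otimes M^*)$. So finite generation and rationality follow from Theorem A.

Give the $z_i$ positive weights that increase fast enough. Then the associated graded algebra of $H$ is $k[z_1,\dots,z_r]/(z_i^{h_i})$, whose cohomology has Poincaré series $(1-t)^{-r}$. The spectral sequence of the filtered bar complex gives $\dim E^n(H)\le\binom{n+r-1}{n}$. This bounds the Krull dimension by $r$. ∎

**Example 9 (positive characteristic is necessary).** Work over a field of characteristic $0$, with the Koszul sign rule. Let $L$ be the graded Lie algebra with basis $u,v,w$ in degrees $2,1,3$, whose only nonzero basic bracket is $[u,v]=w$. Then $U(L)$ is a finitely generated connected graded Hopf algebra of Gelfand–Kirillov dimension $1$.

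Its Chevalley–Eilenberg complex is $\Lambda(a)\otimes k[y,y']$, with $\partial a=\partial y=0$ and $\partial y'=ay$. The cohomology is $k[y]\oplus a\,k[y']$, and all the classes $a(y')^n$ are indecomposable. So Theorem A(a) fails in characteristic $0$, even for cocommutative Hopf algebras. In characteristic $p$ the element $(y')^p$ is a cocycle, which is the simplest instance of the class $\eta$ in Theorem 2.

## References

- [AAPW] N. Andruskiewitsch, I. Angiono, J. Pevtsova, S. Witherspoon, *Cohomology rings of finite-dimensional pointed Hopf algebras over abelian groups*, arXiv:2004.07149.
- [AN] N. Andruskiewitsch, S. Natale, *On the finite generation of the cohomology of abelian extensions of Hopf algebras*, Doc. Math. 31 (2026), 401–433.
- [Dr] C. Drupieski, *Cohomological finite-generation for finite supergroup schemes*, Adv. Math. 288 (2016).
- [EO] P. Etingof, V. Ostrik, *Finite tensor categories*, Mosc. Math. J. 4 (2004).
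- [ESW] K. Erdmann, Ø. Solberg, X. Wang, *The cohomology ring of some Hopf algebras*, arXiv:1710.11558.
- [Ev] L. Evens, *The cohomology ring of a finite group*, Trans. Amer. Math. Soc. 101 (1961).
- [FS] E. Friedlander, A. Suslin, *Cohomology of finite group schemes over a field*, Invent. Math. 127 (1997).
- [LZ] Y.-Y. Li, G.-S. Zhou, *The Adams operators on connected graded Hopf algebras*, arXiv:2402.13774.
- [MM] J. Milnor, J. Moore, *On the structure of Hopf algebras*, Ann. of Math. 81 (1965), 211–264.
- [Mo] S. Montgomery, *Hopf Algebras and Their Actions on Rings*, CBMS 82, AMS, 1993.
- [Ne] C. Negron, *Finite generation of cohomology for Drinfeld doubles of finite group schemes*, Selecta Math. 27 (2021).
- [NP] C. Negron, J. Plavnik, *Cohomology of finite tensor categories: duality and Drinfeld centers*, Trans. Amer. Math. Soc. 375 (2022).
- [NWW1] V. C. Nguyen, X. Wang, S. Witherspoon, *Finite generation of some cohomology rings via twisted tensor product and Anick resolutions*, arXiv:1710.07141.
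- [NWW2] V. C. Nguyen, X. Wang, S. Witherspoon, *New approaches to finite generation of cohomology rings*, arXiv:1911.04552.
- [Ta] J. Tate, *Homology of Noetherian rings and local rings*, Illinois J. Math. 1 (1957).
- [Wa] W. Waterhouse, *Introduction to Affine Group Schemes*, Springer, 1979.
- [Wi] C. Wilkerson, *The cohomology algebras of finite-dimensional Hopf algebras*, Trans. Amer. Math. Soc. 264 (1981), 137–150.
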